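\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\pD}{{}^{p}\!D}

\begin{document}

\title[The decomposition theorem for quasi-excellent schemes]
{The decomposition theorem for quasi-excellent schemes over a field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F20, 13F40, 14G22}
\keywords{Decomposition theorem, hard Lefschetz theorem, local uniformization, quasi-excellent scheme, rigid analytic space}

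\begin{abstract}
We prove the decomposition theorem and the relative hard Lefschetz theorem for $\ell$-adic intersection complexes on quasi-excellent schemes of equal characteristic. This removes the finite type hypothesis from the theorems of Beilinson, Bernstein, Deligne and Gabber. As a corollary, we obtain the decomposition theorem for projective morphisms of rigid analytic spaces in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

We fix a prime number $\ell$. By a \emph{base scheme} we mean a quasi-excellent Noetherian scheme of finite Krull dimension which lies over a field of characteristic different from $\ell$ and is equipped with a dimension function. It need not be of finite type over the field. Examples are the spectra of complete Noetherian local rings and of affinoid algebras containing such a field. Our goal is the following theorem (see \S\ref{sec:main}).

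\begin{maintheorem}\label{MT1}
Let $Y$ be a base scheme and $f:X\to Y$ a proper morphism. Let $F$ be the intersection complex $\IC_X$ with $\Ql$-coefficients, $X$ being integral, or more generally any geometric perverse sheaf on $X$ (Definition~\ref{def:geom}).
\begin{enumerate}
\item There is an isomorphism $Rf_*F\cong\bigoplus_n \pH^n(Rf_*F)[-n]$.
\item Each $\pH^n(Rf_*F)$ is geometric. It is a finite direct sum of intersection complexes $\IC_Z(L)$, where $Z\subset Y$ is an integral closed subscheme and $L$ is a lisse sheaf on a dense regular open subset of $Z$.
\item If $\eta$ is the first Chern class of an $f$-ample line bundle, then
\[
\eta^e:\pH^{-e}(Rf_*F)\longrightarrow \pH^{e}(Rf_*F)(e)
\]
is an isomorphism for every $e\ge0$.
\end{enumerate}
\end{maintheorem}

For algebraic varieties, this is the theorem of Beilinson, Bernstein, Deligne and Gabber \cite{BBDG}. Hodge-theoretic proofs over $\mathbb C$ were given by M.~Saito \cite{MSa}, who also treats projective morphisms of complex analytic spaces, and by de Cataldo and Migliorini \cite{dCM}. Over a discrete valuation ring of equal characteristic, the statement is closely tied to the weight-monodromy theorem of Deligne \cite{De80}, Terasoma \cite{Te} and Ito \cite{Ito}. Gabber's work \cite{Ga,ILO} provides perverse sheaves on all quasi-excellent schemes with a dimension function, but it does not provide the weights on which the known proofs depend. To our knowledge, Main Theorem~\ref{MT1} was open even for $Y=\Spec k[[t_1,\ldots,t_d]]$.

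Bhatt and Hansen constructed perverse sheaves on rigid analytic spaces of characteristic zero, and raised the problem of a decomposition theorem at the end of \cite{BH}. Main Theorem~\ref{MT1} solves it for projective morphisms (see Appendix~\ref{app}).

\begin{maintheorem}\label{MT2}
Let $Y$ be a quasi-compact and quasi-separated rigid space over a non-archimedean field of characteristic zero. Let $f:X\to Y$ be a proper morphism with a relatively ample line bundle. Then the relative hard Lefschetz theorem holds for $Rf_*\IC_X$, and $Rf_*\IC_X$ is a finite direct sum of shifted intermediate extensions of lisse $\Ql$-sheaves on smooth Zariski locally closed subspaces of $Y$. The prime $\ell$ may be equal to the residue characteristic.
\end{maintheorem}

By Popescu's theorem, a proper scheme over $k[[t_1,\ldots,t_d]]$ is the pull-back of an algebraic family. The difficulty is that such a pull-back usually preserves neither intersection complexes nor perversity. We overcome it by the method with which Kurano and Shimomoto \cite[\S4]{KS}, following Gabber, avoid resolution of singularities. We spread out a regular alteration covering. Its members stay regular only near the closed fiber. This is enough, because every point of the proper scheme that refines the covering specializes into that fiber.

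Some other ingredients also have precedents. Preserving regularity by approximation to a finite order is Gabber's technique in \cite[Exp.~III]{ILO}. Uniformization is combined with trace maps in \cite[Exp.~XIII]{ILO} and \cite[\S4.2]{CD}. Our notion of transversality is a variant of T.~Saito's \cite[\S8]{TSa}. The deformation of a formal germ to an algebraic one is modeled on Mostowski's theorem for complex analytic germs \cite{Mo}.

The paper is arranged as follows.

In \S\ref{sec:notation}, we list the facts on perverse sheaves that we use, including the theorem for varieties.

In \S\ref{sec:wlu}, we recall weak local uniformization and spread out the regular schemes that it produces.

In \S\ref{sec:approx}, we prove that the intersection complex of a proper scheme over a power series ring comes from an algebraic family in an equisingular way. This is the central step.

In \S\ref{sec:main}, we deduce Main Theorem~\ref{MT1}.

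Appendix~\ref{app} contains the proof of Main Theorem~\ref{MT2}, an invariant cycle theorem, and a summary of the known cases.

\section{Notation and conventions}\label{sec:notation}

For dimension functions we refer to \cite[Exp.~XIV, \S2]{ILO}. On a regular excellent scheme, $x\mapsto-\dim\cO_{X,x}$ is one. A dimension function $\delta$ on $Y$ induces one on the source of $f:X\to Y$ by
\begin{align*}
\delta(x)&=\delta(f(x))+\operatorname{tr.deg}\bigl(\kappa(x)/\kappa(f(x))\bigr)&&\text{if $f$ is of finite type,}\\
\delta(x)&=\delta(f(x))-\dim\cO_{f^{-1}(f(x)),x}&&\text{if $f$ is regular.}
\end{align*}
These two rules are compatible in cartesian squares.

For a base scheme $X$, put $D(X)=D^b_c(X,\Ql)$. These categories carry the six operations, by Gabber's finiteness theorem \cite[Exp.~XIII]{ILO} and \cite[\S\S6.7--6.8]{BS}. We write $\cH^q$ for ordinary cohomology sheaves and $\pH^n$ for perverse ones. We use the following facts.

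\begin{itemize}
\item[(P1)] There is a duality functor $\bD$ on $D(X)$. It commutes with proper direct images, and exchanges $i^*$ and $i^!$ for a closed immersion $i$. If $X$ is regular and connected and $\delta=n$ at its generic point, the dualizing complex is $\Ql(n)[2n]$. See \cite[Exp.~XVII]{ILO}.

\item[(P2)] The condition that $\cH^q(K)_x=0$ for $q>-\delta(x)$ defines the part $\pD^{\le0}$ of a self-dual $t$-structure. Perverse sheaves have finite length, and finite direct images are $t$-exact. For an open immersion $j$ and a perverse sheaf $M$, the intermediate extension $j_{!*}M$ is a quotient of $\pH^0(j_!M)$. It is the unique perverse extension of $M$ with no non-zero subobject or quotient supported on the complement. See \cite{Ga} and \cite[\S\S1.4, 2.2, 4.3]{BBDG}.

\item[(P3)] Let $i$ be the inclusion of the zero scheme of a function. If $F$ is perverse, then $i^*F\in\pD^{[-1,0]}$ and $i^!F\in\pD^{[0,1]}$. This follows from the affine Lefschetz theorem \cite[Exp.~XV]{ILO} and duality.

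\item[(P4)] Pull-back along a regular morphism of base schemes commutes with $\bD$, with $Rj_*$ for open immersions and with $i^!$ for closed immersions \cite[Exp.~XVII, \S4]{ILO}. It is clearly right $t$-exact. Hence it is $t$-exact and commutes with $j_{!*}$.
\end{itemize}

Adding a constant to $\delta$ only shifts the $t$-structure. Let $Z\subset X$ be an integral closed subscheme with generic point $\zeta$, and $L$ a lisse sheaf on a dense regular open subset of $Z$. We denote by $\IC_Z(L)$ the intermediate extension of $L[\delta(\zeta)]$, and put $\IC_Z=\IC_Z(\Ql)$.

\begin{definition}\label{def:geom}
A perverse sheaf on $X$ is \emph{geometric} if it is a direct summand of a finite direct sum of objects $\pH^n(Rg_*\IC_W)(r)$, with $g:W\to X$ proper and $W$ integral. A perverse sheaf \emph{splits by supports} if it is a finite direct sum of objects $\IC_Z(L)$.
\end{definition}

The next criterion is standard (cf.\ \cite[\S4.1]{dCM}).

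\begin{lemma}\label{lem:split}
For a perverse sheaf $F$ on a base scheme $X$, the following are equivalent.
\begin{itemize}
\item[(a)] $F$ splits by supports.
\item[(b)] For every closed immersion $i:Z\to X$, the natural map $\pH^0(i^!F)\to\pH^0(i^*F)$ is an isomorphism.
\item[(c)] For every geometric point $x$, the map $H^{-\delta(x)}(i_x^!F)\to H^{-\delta(x)}(i_x^*F)$ is bijective. Here $i_x$ is the inclusion of the closed point in the strict localization at $x$.
\end{itemize}
In particular, condition {\rm(a)} passes to direct summands.
\end{lemma}

\begin{proof}
For $F=\IC_Z(L)$, the map in (c) is the identity if $x$ is the generic point of $Z$. Otherwise its source and target are zero. So (a) implies (c).

Assume (c). The map in (b) goes from the largest subobject of $F$ supported on $Z$ to the largest quotient supported on $Z$. Suppose that its kernel $N$ is non-zero, and localize strictly at a generic point $x$ of the support of $N$. Then $N$ lies in $\pH^0(i_x^!F)$ and maps to zero in $\pH^0(i_x^*F)$. This contradicts (c). The dual argument shows that the cokernel is zero, and (b) follows.

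Assume (b). Choose a nowhere dense closed subset $Z$ of the support of $F$, outside which the support is regular and $F$ has lisse cohomology on it. By (b), we have $F=i_*\pH^0(i^!F)\oplus F'$, where $F'$ has no non-zero subobject or quotient supported on $Z$. Then $F'$ splits by supports, by (P2). The other summand satisfies (b) and has smaller support, so (a) follows by Noetherian induction.
\end{proof}

We need the theorem for varieties in the following form.

\begin{theorem}[Beilinson--Bernstein--Deligne--Gabber]\label{thm:BBDG}
Let $Y$ be of finite type over a separably closed field of characteristic different from $\ell$. Let $h:W\to Y$ be proper with $W$ integral, and let $n\in\mathbb Z$.
\begin{itemize}
\item[(A)] $\pH^n(Rh_*\IC_W)$ splits by supports.
\item[(B)] Suppose that $h=fg$ with $g:W\to X$ and $f:X\to Y$ proper, and let $\eta$ be the class of an $f$-ample line bundle. Put $F=\pH^n(Rg_*\IC_W)$. Then $\eta^e:\pH^{-e}(Rf_*F)\to\pH^e(Rf_*F)(e)$ is an isomorphism for all $e\ge0$.
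\end{itemize}
\end{theorem}

See \cite[5.3.8, 5.4.10, 6.2.5, 6.2.10]{BBDG}. The specialization argument of \cite[\S6]{BBDG} applies over any algebraically closed field. Neither assertion is affected by a purely inseparable extension of the ground field, or by passing from $\Ql$ to $\overline{\mathbb Q}_\ell$.

\section{Weak local uniformization and algebraic models}\label{sec:wlu}

We use Gabber's theorem \cite[Exp.~VII, Th\'eor\`eme~1.1]{ILO} in the form given in \cite[Definition~3.2 and Theorem~3.3]{KS}.

\begin{theorem}[Gabber]\label{thm:wlu}
Let $Y$ be a quasi-excellent Noetherian integral scheme. There exist finitely many regular $Y$-schemes $X_i$ of finite type, a proper surjective morphism $V\to Y$, an open covering $V=\bigcup_iV_i$, and $Y$-morphisms $V_i\to X_i$.
\end{theorem}

In this section and the next, $k$ is a separably closed field of characteristic different from $\ell$, and $P=k[[t]]=k[[t_1,\ldots,t_d]]$.

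\begin{definition}
A \emph{chart} is a closed subscheme of some $\bA^N_P$, given together with equations $g_1,\ldots,g_r$ which at each of its points form part of a regular system of parameters of the local ring of $\bA^N_P$.
\end{definition}

Every regular $P$-scheme of finite type is covered by charts. Indeed, it is locally cut out by such equations in a principal open subset $\{u\ne0\}$ of some $\bA^N_P$, and we may add the equation $ux_{N+1}-1$.

\begin{lemma}\label{lem:cover}
Let $Y$ be an integral proper $P$-scheme. There exist a proper birational morphism $\sigma:Y'\to Y$ with $Y'$ integral, a finite locally free morphism $\pi:V\to Y'$ of positive degree, a finite open covering $V=\bigcup_iV_i$, and charts $X_i$, which fit into commutative diagrams of $P$-schemes
\begin{equation}\label{eq:cover}
\begin{array}{ccccc}
V_i&\subset&V&\stackrel{\pi}{\longrightarrow}&Y'\\
{\scriptstyle\psi_i}\downarrow&&&&\downarrow{\scriptstyle\sigma}\\
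X_i&&\longrightarrow&&Y.
\end{array}
\end{equation}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:wlu}. Cover each $X_i$ by finitely many charts, and refine the covering of $V$ accordingly. Replace $V$ by the closure of a closed point of its generic fiber over $Y$, so that $V$ is integral and generically finite over $Y$. By \cite[I, 5.2.2]{RG}, there is a blow-up $Y'\to Y$ in a non-zero ideal such that the strict transform of $V$ is flat over $Y'$. This strict transform is proper, flat and generically finite over $Y'$, so it is finite locally free. We take it as the new $V$ and pull back the open covering.
\end{proof}

The map $k[t]\to P$ is regular. By Popescu's theorem \cite{Po}, $P$ is a filtered colimit of smooth $k[t]$-algebras $B$. A finite diagram of $P$-schemes of finite type has a model over some $B$, and two models become isomorphic further along the system. We say that a statement holds \emph{for large $B$} if it holds for the base changes of a fixed model to all sufficiently late members of the system.

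The following properties of morphisms descend to large $B$: proper, surjective, finite, radicial, \'etale, open or closed immersion, finite locally free of given degree, and having fibers of dimension at most $n$. Finite open coverings and relatively ample line bundles also descend. See \cite[\S\S8--9 and 17.7.8]{EGA}. A subscript $T$ denotes base change to a $B$-scheme $T$.

We attach some regular schemes to each $B$. Let $b\in\Spec B$ be the image of the closed point of $\Spec P$. It is a $k$-rational point. After inverting an element of $B$ that does not vanish at $b$, choose $w_1,\ldots,w_c\in B$ vanishing at $b$ such that $(t,w):\Spec B\to\bA^{d+c}_k$ is \'etale. Let $\varphi_j(t)\in P$ be the image of $w_j$. Subtracting a linear form in $t$ from $w_j$, we arrange that
\begin{equation}\label{eq:second}
\varphi_j\in(t)^2\qquad(j=1,\ldots,c).
\end{equation}
Let $s$ be a new variable. The completion of $B[s]$ along $b$ is $k[s][[t,w]]$. We put
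\[
T_0=\Spec k[s][[t,w]],\qquad z_j=w_j-s\varphi_j(t),\qquad T_j=V(z_1,\ldots,z_j)\subset T_0.
\]
Thus $T_c=\Spec k[s][[t]]$. We also put
\[
S_a=V(s-a)\subset T_c\quad(a=0,1),\qquad \Lambda=V(t)\subset T_c,\qquad B_0=B/(w).
\]
All these schemes are regular. They are excellent by \cite[Main Theorem~2]{KS}. The construction has the following features.
\begin{itemize}
\item The morphism $T_0\to\Spec B$ is regular, because $B[s]$ is excellent.
\item $S_1=\Spec P$, with its given map to $\Spec B$.
\item $S_0$ is the spectrum of the completion of $B_0$ at $b$, so $S_0\to\Spec B_0$ is regular.
\item $\Lambda\cong\bA^1_k$ maps to the point $b$, and contains every closed point of every $T_j$.
\end{itemize}
So $T_c$ is a family joining the given formal germ $S_1$ to the algebraic germ $S_0$. By a \emph{cut} we mean one of the pairs
\[
(T_0,z_1),\ \ldots,\ (T_{c-1},z_c),\quad (T_c,s),\quad (T_c,s-1).
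\]

On each of $\Spec B$, $\Spec B_0$, $T_j$ and $S_a$ we use the dimension function
\begin{equation}\label{eq:delta}
\delta(y)=d-\dim\cO_y,
\end{equation}
and on schemes of finite type over them we use the induced one. These choices are compatible with the two regular morphisms above. For a cut $(T,z)$, the function chosen on $V(z)$ exceeds by $1$ the restriction of the function on $T$.

\begin{lemma}\label{lem:chart}
Let $X$ be a chart, and let $X_B\subset\bA^N_B$ be defined by lifts of its equations. Let $(T,z)$ be a cut, and $\xi\in X_T$ a point at which $z$ vanishes. If $\xi$ specializes in $X_T$ to a point over $\Lambda$, then $\cO_{X_T,\xi}$ is regular and $z$ is part of a regular system of parameters of it.
\end{lemma}

\begin{proof}
The conclusion passes to generalizations inside $V(z)$, so we may assume that $\xi$ lies over $\Lambda$. Let $x$ be its image under $\bA^N_\Lambda\to\bA^N_k$. Then $x$ belongs to the closed fiber of $X$.

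Let $A$ be the local ring of $\bA^N_P$ at $x$, and $A'$ that of $\bA^N_{T_c}$ at $\xi$. The inclusion $P\subset k[s][[t]]$ makes $A'$ flat over $A$, and the closed fiber is a localization of $\kappa(x)[s]$. Hence the equations $g_1,\ldots,g_r$ of $X$ are part of a regular system of parameters of $A'$. If $s-a$ vanishes at $\xi$, it can be added to this list.

Let $\tilde g_i$ be the chosen lift of $g_i$. Its image in $A'$ is obtained by substituting $w=s\varphi(t)$, while $g_i$ is obtained by substituting $w=\varphi(t)$. By (\ref{eq:second}), the two agree modulo $(t)^2$. So we may replace $g_i$ by $\tilde g_i$ in the list. It follows that $z_1,\ldots,z_c,\tilde g_1,\ldots,\tilde g_r$, together with $s-a$ if it vanishes at $\xi$, are part of a regular system of parameters of the local ring of $\bA^N_{T_0}$ at $\xi$. This gives the assertion for every cut.
\end{proof}

\section{An equisingular approximation theorem}\label{sec:approx}

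In this section we approximate intersection complexes over $P$ by algebraic ones. Let $X$ be a base scheme over $k$, let $z:X\to\bA^1_k$ be a function, and let $i:V(z)\to X$ be its zero scheme. Let $J$ be the derived direct image of $\Ql$ under $\mathbb G_m\to\bA^1_k$. There is a distinguished triangle $0_*\Ql(-1)[-2]\to\Ql\to J$. For $K\in D(X)$, put
\[
C_z(K)=i^!(K\otimes z^*J).
\]
This is a triangulated functor of $K$, and we have a distinguished triangle
\begin{equation}\label{eq:triangle}
i^*K(-1)[-2]\stackrel{\theta}{\longrightarrow}i^!K\longrightarrow C_z(K).
\end{equation}

\begin{definition}
We call $K$ \emph{$z$-transversal} if $C_z(K)=0$. A complex $K$ on a $B$-scheme of finite type is \emph{equisingular} if $K_T$ is $z$-transversal for every cut $(T,z)$.
\end{definition}

Let $W$ be an integral proper $P$-scheme which dominates $\Spec P$. Choose a transcendence basis of its function field over that of $P$, and factor the remaining finite extension into a separable and a purely inseparable one. We obtain a dense open subset $j:U\to W$ and morphisms
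\[
U\longrightarrow U'\longrightarrow\bA^m_P,
\]
of which the first is finite, surjective and radicial, and the second is \'etale. For large $B$, these data have models with the same properties.

Let $T$ be one of $\Spec B$, $\Spec B_0$, $T_0,\ldots,T_c$, $S_0$, $S_1$. Then $U_T\to U'_T$ is a finite universal homeomorphism onto a regular scheme. So $\Ql[d+m]$ is perverse on $U_T$, and self-dual up to a Tate twist. We put
\[
I(T)=(j_T)_{!*}\bigl(\Ql[d+m]\bigr)\in D(W_T).
\]
This is the direct sum of the intersection complexes of the closures of the components of $U_T$. It is self-dual up to a twist, and $I(S_1)=\IC_W$.

\begin{theorem}\label{thm:approx}
For large $B$, the complex $I(B)$ is equisingular, and $I(B)_T\cong I(T)$ for $T=T_0,\ldots,T_c,S_0,S_1$.
\end{theorem}

The proof rests on three lemmas. For any morphism $g:X'\to X$ of finite type, pull-back of cohomology with supports gives a map
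\begin{equation}\label{eq:pullback}
g^*C_z(K)\longrightarrow C_z(g^*K),
\end{equation}
which is compatible with composition of morphisms. We keep the letters $z$ and $g$ for the function induced on $X'$ and the morphism induced on zero schemes. In the next two lemmas, $V(z)$ carries the restriction of the dimension function of $X$.

\begin{lemma}\label{lem:basic}
Let $X$, $z$ and $i$ be as above.
\begin{enumerate}
\item If $g:X'\to X$ is proper, then $C_z\circ Rg_*\cong Rg_*\circ C_z$. Under this isomorphism, the map induced by $K\to Rg_*g^*K$ is adjoint to {\rm(\ref{eq:pullback})}.
\item Let $x\in V(z)$. Suppose that $\cO_{X,x}$ is regular, that $z$ is part of a regular system of parameters, and that $K$ has lisse cohomology sheaves. Then $C_z(K)_x=0$.
\item If $K$ is $z$-transversal, so is every $\pH^n(K)$, and
\[
i^*\pH^n(K)[-1]=\pH^n(i^*K[-1]).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
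Assertion (1) follows from the projection formula, since cohomology with supports commutes with direct images.

For (2), we may assume by excellence that $X$ is regular and $V(z)$ is a regular divisor. Let $u$ be the inclusion of its complement. Absolute purity \cite[Exp.~XVI]{ILO} says that $z^*J\to Ru_*\Ql$ is an isomorphism. Hence $K\otimes z^*J=Ru_*u^*K$, and $i^!$ kills this complex.

We prove (3). By (P3) and (\ref{eq:triangle}),
\begin{equation}\label{eq:amplitude}
C_z(F)\in\pD^{[0,1]}\quad\text{for every perverse sheaf }F.
\end{equation}
Suppose that $n$ is the least integer with $C_z(\pH^nK)\ne0$. Then ${}^p\tau_{\ge n}K$ is transversal, so
\[
C_z(\pH^nK)[-n]\cong C_z({}^p\tau_{>n}K)[-1].
\]
The left side lies in $\pD^{\le n+1}$ and the right side in $\pD^{\ge n+2}$. Both are therefore zero, a contradiction.

If $F$ is perverse and transversal, then $i^*F[-1]\cong i^!F(1)[1]$. By (P3), this object lies in $\pD^{\ge0}\cap\pD^{\le0}$. Thus $i^*[-1]$ sends every $\pH^n(K)$ to a perverse sheaf, and the formula follows.
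\end{proof}

We apply this to the cuts in turn, starting with (P4) for $T_0\to\Spec B$. The shift $[-1]$ is absorbed by the convention (\ref{eq:delta}). Together with proper base change, we get the following.

\begin{corollary}\label{cor:equi}
Equisingular complexes are stable under cones, proper direct images and perverse cohomology. If $K$ is equisingular, then $(\pH^nK)_T=\pH^n(K_T)$ for $T=T_0,\ldots,T_c,S_0,S_1$, functorially in $K$.
\end{corollary}

\begin{lemma}\label{lem:IC}
Let $j:U\to X$ be an open immersion, and $M$ a perverse sheaf on $U$ which is self-dual up to a twist. Assume that $j_!M$ is $z$-transversal. Then $I=j_{!*}M$ is $z$-transversal. Moreover, $i^*I[-1]$ is the intermediate extension of its restriction to $U\cap V(z)$.
\end{lemma}

\begin{proof}
Put $G=\pH^0(j_!M)$, and let $N$ be the kernel of the surjection $G\to I$. By Lemma~\ref{lem:basic}(3), $G$ is transversal. Hence $C_z(I)\cong C_z(N)[1]$, and (\ref{eq:amplitude}) gives $\pH^1(C_z(I))=0$. From (\ref{eq:triangle}) and (P3) we have an exact sequence
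\[
\pH^{-1}(i^*I)(-1)\stackrel{\theta}{\longrightarrow}\pH^1(i^!I)\longrightarrow\pH^1(C_z(I))\longrightarrow\pH^0(i^*I)(-1)\longrightarrow0.
\]
So $i^*I[-1]$ is perverse and the displayed map $\theta$ is surjective.

Since $I$ is self-dual up to a twist, $i^!I[1]$ is a twist of the dual of $i^*I[-1]$. It is therefore a perverse sheaf of the same length. Consequently $\theta$ is an isomorphism, and $I$ is transversal.

Now $N$ is transversal as well, so $i^*N[-1]$ is perverse. Thus $i^*I[-1]$ is a quotient of
\[
i^*G[-1]=\pH^0(i^*j_!M[-1]).
\]
The complex $i^*j_!M[-1]$ is the extension by zero of a perverse sheaf on $U\cap V(z)$. Hence $i^*I[-1]$ has no non-zero quotient supported outside $U$. It is self-dual up to a twist, because $\theta$ is an isomorphism. So it has no such subobject either, and we conclude by (P2).
\end{proof}

The next lemma is where weak local uniformization is used.

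\begin{lemma}\label{lem:key}
Let $Y$ be a proper $P$-scheme. For large $B$, the constant sheaf $\Ql$ on $Y_B$ is equisingular.
\end{lemma}

\begin{proof}
We use induction on $n=\dim Y$, starting with the empty scheme. Only finitely many $P$-schemes and morphisms occur below, and they are chosen independently of $B$. We take $B$ so large that all of them descend with their stated properties, and that the induction hypothesis applies to the proper schemes of dimension less than $n$ among them. Fix a cut $(T,z)$. For one of our $P$-schemes $X$, write $C(X)$ for the complex $C_z(\Ql)$ formed on $X_T$. We must show that $C(Y)=0$.

Suppose that $\sigma:Y'\to Y$ is proper and is an isomorphism outside a closed subset $Z\subset Y$, where $Z$ and $Z'=\sigma^{-1}(Z)$ have dimension less than $n$. By proper base change, the cone of $\Ql\to R\sigma_*\Ql$ on $Y_T$ is the direct image of the corresponding cone for $Z'_T\to Z_T$. The latter is transversal by induction and Lemma~\ref{lem:basic}(1). Therefore the pull-back map is an isomorphism
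\begin{equation}\label{eq:blowup}
C(Y)\stackrel{\sim}{\longrightarrow}R\sigma_*C(Y').
\end{equation}

A surjective closed immersion does not change the \'etale topos, so we may assume that $Y$ is reduced. Applying (\ref{eq:blowup}) to the disjoint union of its irreducible components, we may assume that $Y$ is integral.

\begin{claim}\label{claim:zero}
Let $\sigma:Y'\to Y$ be as in Lemma~\ref{lem:cover}. Then $\sigma^*C(Y)\to C(Y')$ is zero on all cohomology sheaves.
\end{claim}

\begin{proof}[Proof of the claim]
We use the base change of (\ref{eq:cover}) to $T$. Let $y'$ be a geometric point of $Y'_T$ at which $z$ vanishes, and let $y$ be its image in $Y_T$. Since $\pi$ is finite locally free of positive degree, the trace map \cite[Exp.~XVII, 6.2.3]{SGA4} splits $\Ql\to\pi_*\Ql$. By Lemma~\ref{lem:basic}(1), the map
\[
\cH^q(C(Y'))_{y'}\longrightarrow\bigoplus_{\pi(v)=y'}\cH^q(C(V))_v
\]
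is injective. It is thus enough to show that $C(Y)_y\to C(V)_v$ is zero for each $v$.

The scheme $V_T$ is proper over $T$, and all closed points of $T$ lie in $\Lambda$. So $v$ specializes to a point $v_0$ over $\Lambda$. Choose $i$ with $v_0\in V_{i,T}$. Then $v\in V_{i,T}$, and $\psi_i(v)$ specializes to $\psi_i(v_0)$ in $X_{i,T}$. Lemmas~\ref{lem:chart} and \ref{lem:basic}(2) give $C(X_i)_{\psi_i(v)}=0$. By the commutativity of (\ref{eq:cover}), the map $C(Y)_y\to C(V)_v$ factors through this stalk.
\end{proof}

Apply Lemma~\ref{lem:cover} repeatedly to obtain a tower
\[
Y^{2n+1}\longrightarrow\cdots\longrightarrow Y^1\longrightarrow Y^0=Y.
\]
Each $Y^r$ is integral of dimension $n$. Hence the fibers of $Y^r\to Y$ have dimension at most $n$, and for large $B$ the same is true of $Y^r_T\to Y_T$. Both (\ref{eq:blowup}) and Claim~\ref{claim:zero} apply to each step of the tower.

Let $y$ be a geometric point of $Y_T$ at which $z$ vanishes, and let $E^r$ be the fiber of $Y^r_T$ over $y$. Fix $q$ and put $M_r=H^q(E^r,C(Y^r))$. By (\ref{eq:blowup}) and proper base change, the maps
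\begin{equation}\label{eq:chain}
\cH^q(C(Y))_y=M_0\longrightarrow M_1\longrightarrow\cdots\longrightarrow M_{2n+1}
\end{equation}
are isomorphisms.

On the other hand, consider the spectral sequences
\[
E_2^{\alpha\beta}=H^\alpha\bigl(E^r,\cH^\beta(C(Y^r))\bigr)\Longrightarrow H^{\alpha+\beta}(E^r,C(Y^r)).
\]
Their terms vanish unless $0\le\alpha\le2n$. So they define filtrations with $\mathrm{Fil}^0M_r=M_r$ and $\mathrm{Fil}^{2n+1}M_r=0$. By Claim~\ref{claim:zero}, the transition maps are zero on the $E_2$-terms. Hence they send $\mathrm{Fil}^\alpha M_r$ into $\mathrm{Fil}^{\alpha+1}M_{r+1}$, and the composite (\ref{eq:chain}) is zero. We conclude that $M_0=0$. As $y$ and $q$ were arbitrary, $C(Y)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Apply Lemma~\ref{lem:key} to $W$ and to $W\setminus U$. For large $B$, it follows that $(j_B)_!\Ql$ is equisingular. In other words, $(j_T)_!\Ql$ is $z$-transversal for every cut $(T,z)$.

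We have $I(B)_{T_0}\cong I(T_0)$ by (P4). Let $(T,z)$ be a cut, with zero scheme $T'$. By Lemma~\ref{lem:IC} and the convention (\ref{eq:delta}), the complex $I(T)$ is $z$-transversal and its restriction to $W_{T'}$ is $I(T')$. Going through the cuts in order, we obtain both assertions.
\end{proof}

\section{Decomposition theorem for quasi-excellent schemes}\label{sec:main}

We first extend Theorem~\ref{thm:BBDG}. Main Theorem~\ref{MT1} will be a formal consequence.

\begin{theorem}\label{thm:AB}
Assertions {\rm(A)} and {\rm(B)} of Theorem~\ref{thm:BBDG} hold for every base scheme $Y$.
\end{theorem}

\begin{proof}
{\bf Step 1.} We reduce to the situation of \S\ref{sec:approx}.

Assertion (B) can be checked on stalks, and (A) can be checked one point at a time by Lemma~\ref{lem:split}(c). Fix a geometric point $y$ of $Y$, and let $A$ be the completion of the strict henselization at $y$. The morphism $\Spec A\to Y$ is regular, since $Y$ is quasi-excellent. By (P4), the pull-back of $\IC_W$ is the direct sum of the intersection complexes of the components of $W\times_Y\Spec A$.

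By (P4) and proper base change, we may thus assume that $Y=\Spec A$, with $A$ complete local and with separably closed residue field $k$. We normalize $\delta$ to be $0$ at the closed point. It suffices to prove (B), and condition (c) of Lemma~\ref{lem:split} at the closed point for $\pH^n(Rh_*\IC_W)$.

Replacing $X$ and $Y$ by the images of $W$, we may assume that $A$ is a domain and $h$ is dominant. As $A$ contains a field, it is a finite extension of a subring $P=k[[t_1,\ldots,t_d]]$. Direct image along $\Spec A\to\Spec P$ is $t$-exact and conservative. It does not change $i^*$ or $i^!$ at the closed point. So we may assume that $Y=\Spec P$.

Choose $B$ so large that Theorem~\ref{thm:approx} holds. For (B), we also require that $g$, $f$ and the ample line bundle descend to $B$.

\medskip
\noindent{\bf Step 2.} We prove (B). Put
\[
F_B=\pH^n\bigl(Rg_{B*}I(B)\bigr),\qquad K_B=Rf_{B*}F_B.
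\]
By Theorem~\ref{thm:approx} and Corollary~\ref{cor:equi}, these complexes are equisingular, and their pull-backs to $S_1=\Spec P$ are $F$ and $Rf_*F$. The complex $I(B)$ is a direct sum of intersection complexes of varieties. So Theorem~\ref{thm:BBDG}(B) shows that
\[
\eta^e:\pH^{-e}(K_B)\longrightarrow\pH^e(K_B)(e)
\]
is an isomorphism. By Corollary~\ref{cor:equi}, its pull-back to $S_1$ is the map in (B).

\medskip
\noindent{\bf Step 3.} We prove condition (c) at the closed point. Put
\[
G^n=\pH^n\bigl(Rh_{B*}I(B)\bigr).
\]
It is equisingular, and $G^n_T=\pH^n(Rh_{T*}I(T))$ for $T=T_c,S_0,S_1$. Let $\iota_a$ be the inclusion of the closed point of $S_a$, and consider
\[
\alpha_a:H^0(\iota_a^!G^n_{S_a})\longrightarrow H^0(\iota_a^*G^n_{S_a})\qquad(a=0,1).
\]
We have to show that $\alpha_1$ is bijective.

The morphism $S_0\to\Spec B_0$ is regular. By (P4), $G^n_{S_0}$ is the pull-back of the perverse sheaf $\pH^n(Rh_{B_0*}I(B_0))$, which splits by supports by Theorem~\ref{thm:BBDG}(A). Lemma~\ref{lem:split} at the point $b$, together with (P4), shows that $\alpha_0$ is bijective. We now compare $\alpha_0$ and $\alpha_1$. Write $G=G^n_{T_c}$, and let $\iota:\Lambda\to T_c$ be the inclusion.

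\begin{claim}\label{claim:lisse}
The complexes $\iota^!G$ and $\iota^*G$ have lisse cohomology sheaves. For $a=0,1$, the stalk of $\cH^0(\iota^!G)\to\cH^0(\iota^*G)$ at $s=a$ is $\alpha_a$.
\end{claim}

\begin{proof}[Proof of the claim]
Since $\Lambda$ maps to the point $b$, the complex $\iota^*G^r_{T_c}$ has constant cohomology sheaves for every $r$. As $I(T_c)$ is self-dual up to a twist, $\bD G$ is a twist of $G^{-n}_{T_c}$. Hence $\iota^!G=\bD\iota^*\bD G$ has lisse cohomology sheaves on the regular scheme $\Lambda$.

Let $u$ be the inclusion of $T_c\setminus\Lambda$, and put $N=Ru_*u^*G$. In the triangle
\begin{equation}\label{eq:local}
\iota_*\iota^!G\longrightarrow G\longrightarrow N,
\end{equation}
the first term is $(s-a)$-transversal by Lemma~\ref{lem:basic}(1) and (2). The second term is so because $G^n$ is equisingular. Therefore $N$ is $(s-a)$-transversal, that is, $\epsilon^*N\cong\epsilon^!N(1)[2]$ for the inclusion $\epsilon:S_a\to T_c$.

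Now $\epsilon\iota_a$ factors through $\iota$, and $\iota^!N=0$. It follows that $\iota_a^!\epsilon^*N=0$. Applying $\iota_a^!\epsilon^*$ to (\ref{eq:local}), we find that the first arrow identifies the stalk of $\iota^!G$ at $s=a$ with $\iota_a^!G^n_{S_a}$. This identification commutes with the maps to the stalk of $G$, because it is induced by $\iota_*\iota^!G\to G$.
\end{proof}

A morphism of lisse sheaves on the connected scheme $\Lambda$ which is bijective on one stalk is bijective on all stalks. Hence $\alpha_1$ is bijective, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{MT1}]
Theorem~\ref{thm:AB} gives (3), since the Lefschetz map is functorial in $F$. Together with Lemma~\ref{lem:split}, it also shows that every geometric perverse sheaf on a base scheme splits by supports.

Call a complex $K$ \emph{split} if there is a map $\bigoplus_n\pH^n(K)[-n]\to K$ inducing the identity on perverse cohomology. Such a map is an isomorphism. A direct summand of a split complex is split, as one sees by composing with the inclusion and the projection.

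We show that $Rh_*\IC_W$ is split for every proper morphism $h$ from an integral scheme $W$ to a base scheme. If there is an $h$-ample line bundle, this follows from (3) and Deligne's Lefschetz criterion \cite{De94}, which holds for any bounded $t$-structure. In general, Chow's lemma gives a birational morphism $\sigma:W'\to W$, with $W'$ integral, such that $\sigma$ and $h\sigma$ are projective. The complex $R\sigma_*\IC_{W'}$ is split. Its $\pH^0$ splits by supports and agrees generically with $\IC_W$. So $\IC_W$ is a direct summand of $R\sigma_*\IC_{W'}$. Then $Rh_*\IC_W$ is a direct summand of the split complex $R(h\sigma)_*\IC_{W'}$.

For (1) and (2), it is enough to treat $F=\pH^n(Rg_*\IC_W)$ with $g:W\to X$ proper. By what we have just proved, $F$ is a direct summand of $Rg_*\IC_W[n]$. Hence $Rf_*F$ is a direct summand of $R(fg)_*\IC_W[n]$. It is therefore split, and its perverse cohomology sheaves are geometric.
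\end{proof}

\appendix
\section{Rigid spaces, invariant cycles and known cases}\label{app}

For quasi-compact and quasi-separated rigid spaces of characteristic zero, we use the following results of \cite[\S\S3--4]{BH}, which hold for every $\ell$. Zariski-constructible $\Ql$-complexes are stable under proper direct images, and under $i^*$ and $i^!$ for closed immersions. They carry a perverse $t$-structure of local nature. For schemes of finite type over an affinoid algebra, analytification is $t$-exact, and it is compatible with these operations and with intersection complexes.

\begin{proof}[Proof of Main Theorem~\ref{MT2}]
Let $\operatorname{Sp}A\subset Y$ be an affinoid open subset. The ring $A$ is excellent \cite{Ki}, and $\Spec A$ is a base scheme with $\delta(y)=\dim\overline{\{y\}}$. By relative GAGA (see \cite{Con}), the restriction of $f$ over $\operatorname{Sp}A$ and the ample line bundle come from a projective $A$-scheme. Every closed analytic subspace of $\operatorname{Sp}A$ comes from $\Spec A$.

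Put $K=Rf_*\IC_X$, and let $i$ be any closed immersion into $Y$. By Main Theorem~\ref{MT1} and Lemma~\ref{lem:split}, the maps
\[
\eta^e:\pH^{-e}(K)\to\pH^e(K)(e),\qquad \pH^0\bigl(i^!\,\pH^n(K)\bigr)\to\pH^0\bigl(i^*\,\pH^n(K)\bigr)
\]
are isomorphisms over every affinoid open subset. Hence they are isomorphisms on $Y$.

The first family of isomorphisms gives $K\cong\bigoplus_n\pH^n(K)[-n]$ by \cite{De94}. The second is condition (b) of Lemma~\ref{lem:split} for $\pH^n(K)$. A Zariski-constructible complex is lisse on a dense smooth Zariski open subset of its support. So the proof that (b) implies (a) applies, by induction on the dimension of the support, and gives the required decomposition of $\pH^n(K)$.
\end{proof}

As in \cite[6.2.9]{BBDG}, the decomposition theorem yields a local invariant cycle theorem.

\begin{corollary}
Let $Y$ be an integral base scheme, and $f:X\to Y$ a proper morphism with $X$ regular and connected. Let $j:U\to Y$ be a dense regular open subset on which all $R^qf_*\Ql$ are lisse. Then the map of sheaves $R^qf_*\Ql\to j_*j^*R^qf_*\Ql$ is a split surjection for every $q$.
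\end{corollary}

\begin{proof}
By Main Theorem~\ref{MT1}, $Rf_*\Ql$ is a direct sum of shifts of objects $\IC_Z(L)$. Each summand has lisse cohomology on $U$, so those with $Z\ne Y$ vanish there. If $Z=Y$, we may take $L$ lisse on $U$, and the lowest cohomology sheaf of $\IC_Y(L)$ is $j_*L$. The sum of those sheaves $j_*L$ which occur in degree $q$ is a direct summand of $R^qf_*\Ql$, and it maps isomorphically onto $j_*j^*R^qf_*\Ql$.
\end{proof}

The table lists the settings discussed in this paper in which $Rf_*\IC_X$ is a direct sum of shifted intersection complexes.
\[
\begin{tabular}{|l|l|l|}
\hline
Target $Y$ & Morphism $f$ & Reference\\
\hline\hline
algebraic variety & proper & \cite{BBDG}\\ \hline
complex analytic space & projective & \cite{MSa}\\ \hline
base scheme & proper & Main Theorem~\ref{MT1}\\ \hline
rigid space of characteristic $0$ & projective & Main Theorem~\ref{MT2}\\ \hline
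\end{tabular}
\]

We end with three limits on these statements. First, the sheaves $L$ need not be semisimple, in contrast with the case of varieties over an algebraically closed field. The Tate curve over $k((t))$ has non-trivial unipotent monodromy. Second, Main Theorem~\ref{MT2} fails for general proper morphisms. A Hopf surface fibered in elliptic curves over $\mathbb P^1$ has first Betti number $1$, whereas a decomposition would force it to be $2$. Third, we prove nothing for schemes of mixed characteristic. There the statement would contain the local invariant cycle conjecture over $p$-adic rings.

\end{document}
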